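\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\be}{\mathbf e}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\hr}{\hat\rho}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}

\title{A refined $q$-TSPP theorem and the correlations\\ of totally symmetric plane partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We refine the orbit-counting generating function for totally symmetric plane partitions by the value of the corner entry, and deduce an explicit Pfaffian formula for all local correlations. The proofs need no computer and do not assume the Andrews--Robbins product formula, which they yield as a special case.
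\end{abstract}

\noindent\emph{Keywords:} enumerative combinatorics $|$ plane partitions $|$ $q$-difference equations

\section{Invocation}

The last of the product formulas in Richard Stanley's list of symmetry classes of plane partitions~\cite{Sta} to be proved was the $q$-TSPP formula of George Andrews and David Robbins. Soichi Okada~\cite{O} reduced it to a determinant in 1989. John Stembridge~\cite{Ste95} settled the case $q=1$, of which Andrews, Peter Paule and Carsten Schneider~\cite{APS} gave another proof. The general case is due to Christoph Koutschan, Manuel Kauers and Doron Zeilberger~\cite{KKZ}. Their proof, the only one we know of, rests on several gigabytes of computer-generated certificates.

For neighbouring families much finer results exist. Descending plane partitions and alternating sign matrices have been counted according to a boundary statistic~\cite{MRR,Z}. Correlation kernels are known for symmetric plane partitions~\cite{BBNV} and for totally symmetric self-complementary ones~\cite{AC}. We have found no result of either kind for the totally symmetric class, even at $q=1$; the recent papers~\cite{FS,HS} concern a different weight. This article supplies both.

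We regard a plane partition $\pi=(\pi_{i,j})$ as the set of triples $(i,j,k)$ with $1\le k\le\pi_{i,j}$. It is \emph{totally symmetric} (a TSPP) if this set is invariant under permutations of the coordinates. Let $T(n)$ be the set of TSPPs inside $\{1,\dots,n\}^3$, let $|\pi/S_3|$ be the number of orbits of~$\pi$, and put
\[
Z_n=\sum_{\pi\in T(n)}q^{|\pi/S_3|},\qquad
Z_{n,r}=\sum_{\pi\in T(n),\ \pi_{1,n}=r}q^{|\pi/S_3|}.
\]
We write $(a;q)_k=\prod_{i=0}^{k-1}(1-aq^i)$ and $\qb Nk=(q^{N-k+1};q)_k/(q;q)_k$ for $k\ge0$ and any integer~$N$. For $n\ge1$ define
\[
p_{n,k}(q)=q^{(n+1)k}\,\frac{\qb{n-1+k}{k}\qb{2n-1-k}{n}}{\qb{3n-1}{n-1}},
\qquad
L_{n,r}(q)=\sum_{k=r}^{n-1}p_{n,k}(q)\,\frac{q^r(-q;q)_{r-1}}{(-q;q)_k},
\]
where the numerator $q^r(-q;q)_{r-1}$ is to be read as $1$ when $r=0$.

\begin{thm}\label{main}
For $n\ge1$ and $0\le r\le n$,
\[
Z_{n,r}=\frac{L_{n,r}(q)+q^nL_{n,n-r}(1/q)}{1+q^n}
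\prod_{1\le i\le j\le k\le n}\frac{1-q^{i+j+k-1}}{1-q^{i+j+k-2}}.
\]
\end{thm}

At $q=1$ the values for $n=2,3,4$ are $(2,1,2)$, $(5,3,3,5)$ and $(16,11,12,11,16)$. Comparing coefficients of $z^{n-1}$ in $(z;q)_{n+1}^{-1}(q^{n+1}z;q)_n^{-1}=(z;q)_{2n+1}^{-1}$ gives $\sum_kp_{n,k}=1$. Since $\sum_{r=0}^kq^r(-q;q)_{r-1}=(-q;q)_k$, it follows that
\begin{equation}\label{sumL}
\sum_{r=0}^nL_{n,r}(q)=1 .
\end{equation}
Summing Theorem~\ref{main} over $r$ therefore gives the theorem of~\cite{KKZ}.

\medskip\noindent\emph{Outline of the proof.}
Section~\ref{paths} starts from Okada's sum of minors and shows that the refined numbers are determined, up to a common factor, by a linear system. In Section~\ref{sym} the system becomes an equation between rational functions. It involves an operator of order three, and a basic hypergeometric function adapted to this operator provides the key identity. In Section~\ref{solve} we write down the solution and find the common factor.

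\medskip
The corner entry records one lozenge next to the boundary of the tiling associated with~$\pi$. One would like to prescribe any number of lozenges, anywhere. Theorem~\ref{corr} in Section~\ref{shield} does this, with a kernel built from the numbers of Theorem~\ref{main}.

The plan of identifying a vector of boundary data through a linear system, instead of evaluating a determinant directly, goes back to William Mills, Robbins and Howard Rumsey~\cite{MRR}. In another form it also underlies~\cite{KKZ}.

\section{The Catalogue of Ships}\label{paths}

Consider the graph on the points $(a,b)$, $a,b\ge0$, with \emph{diagonal steps} $(a,b)\to(a+1,b-1)$ of weight $q^b$ and, for $a\ge1$, \emph{vertical steps} $(a,b)\to(a,b-1)$ of weight~$1$. Let $g(P,Q)$ be the total weight of the paths from $P$ to $Q$, with $g(P,P)=1$. For $a\ge1$, $c\ge0$ and $b\ge b'$,
\[
g((a,b),(a+c,b'))=q^{cb'+\binom{c+1}2}\qb{b-b'}{c},\qquad
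f_{a,b}(z):=\sum_jg((a,b),(j,0))z^j=z^a(-qz;q)_b .
\]
A path from $(0,i)$ to $(j,0)$ encodes a strict partition with largest part $i$ and $j$ parts, the parts being the heights at which diagonal steps begin. These paths have total weight
\[
M_{ij}=q^{i+\binom j2}\qb{i-1}{j-1}\qquad(i,j\ge1).
\]
We identify row vectors with polynomials in $z$, so that row $i$ of $M$ is $M_i=q^if_{1,i-1}$.

The $c$-th \emph{layer} of a TSPP is the strict partition $\lambda^{(c)}$ formed by the positive numbers among $\pi_{c,j}-j+1$, $j\ge c$. The sizes of the layers add up to $|\pi/S_3|$. A sequence of strict partitions arises from an element of $T(n)$ exactly when $\lambda^{(1)}_1\le n$ and $\lambda^{(c+1)}_s\le\lambda^{(c)}_{s+1}$ for all $c,s$. The path of $\lambda$ has abscissa $\#\{s:\lambda_s>b\}$ at height $b$, so the second condition says that each path lies strictly to the left of the preceding one. Thus $T(n)$ corresponds to the families of vertex-disjoint paths from some of the points $(0,1),\dots,(0,n)$ to the horizontal axis. By the Lindstr\"om--Gessel--Viennot lemma~\cite{GV,Lin},
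\[
Z_n=\sum_{I,J}\det M_{IJ},
\]
where $I,J\subseteq\{1,\dots,n\}$ and $|I|=|J|$. This reduction is Okada's~\cite{O}; see also~\cite{Ste90}.

\subsection*{A linear system}

Fix $n\ge0$. For $0\le i,j\le n$ put
\begin{equation}\label{uv}
u_i=\sum_{I,J}(-1)^{\#\{a\in I:\,a>i\}}\det M_{IJ},\qquad
v_j=\sum_{I,J}(-1)^{\#\{b\in J:\,b>j\}}\det M_{IJ}.
\end{equation}
Then $u_n=v_n=Z_n$. For a row vector $f=\sum_{j\ge1}f_jz^j$, append $f$ as a last row to the rows $I$ of $M$, add up all maximal minors, and sum over $I\subseteq\{1,\dots,n\}$. Call the result $\ell_n(f)$. Expanding along the last row, or moving that row to its natural position, we find
\begin{equation}\label{ell}
\ell_n(z^j)=\begin{cases}\frac12(v_{j-1}+v_j)&(1\le j\le n),\\ Z_n&(j>n),\end{cases}
\qquad \ell_n(M_i)=\tfrac12(u_i-u_{i-1})\quad(1\le i\le n).
\end{equation}
The same holds with rows and columns exchanged. Since $\ell_n$ is linear, the numbers \eqref{uv} satisfy
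\begin{alignat}{2}
u_0&=v_0,\label{S0}\\
u_i-u_{i-1}&=\sum_{j=1}^nM_{ij}(v_{j-1}+v_j)&\qquad&(1\le i\le n),\label{S1}\\
v_j-v_{j-1}&=\sum_{i=1}^nM_{ij}(u_{i-1}+u_i)&&(1\le j\le n).\label{S2}
\end{alignat}
These are $2n+1$ equations in $2n+2$ unknowns. They are independent at $q=0$, where $M=0$. Hence \emph{every solution over $\mathbb Q(q)$ is a multiple of \eqref{uv}}.

\subsection*{The refined numbers}

Let $\pi\in T(n+1)$ and $r=\pi_{1,n+1}$. By symmetry, $r$ is also the number of entries equal to $n+1$ in the first row. If $r=0$, then $\pi\in T(n)$. If $r=n+1$, the first path is entirely diagonal and the others form an arbitrary element of $T(n)$. So
\begin{equation}\label{ends}
Z_{n+1,0}=Z_n,\qquad Z_{n+1,n+1}=q^{\binom{n+2}2}Z_n.
\end{equation}
For $1\le r\le n$, the first path leaves $(0,n+1)$ by $r$ diagonal steps and then takes a vertical step to $(r,n-r)$. No other path can reach the line $a+b=n+1$, so the Lindstr\"om--Gessel--Viennot lemma gives
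\begin{equation}\label{dent}
Z_{n+1,r}=q^{(n+1)+n+\dots+(n+2-r)}\,\ell_n(f_{r,n-r}).
\end{equation}

\begin{lem}\label{alpha}
For $a\ge1$ and $b\ge0$, the value of $\ell_n$ on the part of $f_{a,b}$ of degree at most $n$ is
\[
q^{\binom a2-a(n+1)}\sum_{r=a}^n\qb{b-n+r-1}{r-a}Z_{n+1,r}.
\]
\end{lem}

\begin{proof}
Suppose $a+b>n$. A path from $(a,b)$ ends at abscissa at most $n$ exactly when it takes one of the steps $(r,n+1-r)\to(r,n-r)$. Therefore
\[
f_{a,b}\equiv\sum_{r=a}^nq^{(n+2-r)+\dots+(n+1-a)}\qb{b-n+r-1}{r-a}f_{r,n-r}\pmod{z^{n+1}}.
\]
The coefficients on both sides are polynomials in $q^b$, so the congruence holds for all $b\ge0$. Now apply~\eqref{dent}.
\end{proof}

\section{The Wooden Horse}\label{sym}

\subsection*{A symmetry of order three}

Let $R$ be the space of rational functions of $x$ over $\mathbb Q(q)$ whose only finite poles are at $0$, of any order, and at $1,q^{-1},q^{-2},\dots$, of order at most one. Define
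\[
(\theta_1f)(x)=xf(x),\qquad(\theta_2f)(x)=\frac{f(qx)}{1-x},\qquad
\tau=\theta_1\theta_2,\qquad\theta_3=-\tau^{-1}.
\]
These are invertible operators on $R$, and $(\theta_2^{-1}f)(x)=(1-x/q)f(x/q)$. With indices modulo~$3$,
\[
\theta_{k+1}\theta_k=q\,\theta_k\theta_{k+1},\qquad\theta_k\theta_{k+1}\theta_{k+2}=-1.
\]
So the algebra $\mathcal A$ with basis $\theta_1^a\theta_2^b$ ($a,b\in\mathbb Z$) has an automorphism $\sigma:\theta_k\mapsto\theta_{k+1}$.

Let $\one$ be the constant function and $\be=\theta_2\one=(1+\tau)\one=1/(1-x)$. We have $\theta_1^a\theta_2^b\one=x^a/(x;q)_b$, where $1/(x;q)_{-b}=(xq^{-b};q)_b$, and $\one$ is annihilated by $N=1-\theta_2+\tau$. Modulo the left ideal $\mathcal AN$ we have
\[
\theta_1^a\theta_2^b\equiv\theta_1^a\theta_2^{b+1}-q^b\theta_1^{a+1}\theta_2^{b+1}.
\]
These relations reduce every monomial to a combination of the $\theta_1^a$ ($a\in\mathbb Z$) and the $\theta_2^b$ ($b\ge1$), which send $\one$ to a basis of $R$. Hence $R\cong\mathcal A/\mathcal AN$. Since $\sigma(N)\tau=(1-\theta_3-\theta_1^{-1})\tau=N$, the rule
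\[
\rho(D\one)=\sigma(D)\,\tau\one\qquad(D\in\mathcal A)
\]
defines a linear operator on $R$, and $\rho D=\sigma(D)\rho$. We compute $\rho\one=x/(1-x)$, $\rho^2\one=-\be$ and $\rho^3\one=\one$. Thus $\rho^3=1$ and $(1+\rho+\rho^2)\one=0$. Also
\begin{equation}\label{rhox}
\rho(x^j)=\frac{q^jx}{(x;q)_{j+1}} .
\end{equation}
We need a second operator of order three, $\hr=-\theta_2\rho$, which fixes $\be$, and the three operators
\[
A=-1-\theta_1,\qquad B=1+\theta_2^{-1},\qquad C=\theta_1-\theta_2^{-1}=-(1-\tau)\theta_2^{-1}.
\]
The rule $\rho D=\sigma(D)\rho$ gives
\begin{equation}\label{ABC}
A+B+C=0,\qquad\rho A=B\hr,\qquad\rho B=C\hr,\qquad\rho C=A\hr .
\end{equation}

\begin{lem}\label{inv}
\textup{(a)} A $\rho$-invariant element of $R$ without a pole at $0$ is zero.

\textup{(b)} Every $\hr$-invariant element of $R$ has the form $\bu+\hr\bu+\hr^2\bu+c\,\be$, with a polynomial $\bu$ and a constant~$c$.
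\end{lem}

\begin{proof}
(a) For $j\ge1$, the function $\rho^2x^j=-\theta_3^j\be$ is a nonzero multiple of $x^{-j}/(x;q)_{1-j}$. Looking at poles, we see that $\one,\rho\one$ and the triples $x^j,\rho x^j,\rho^2x^j$ ($j\ge1$) form a basis of $R$. The span of $\one,\rho\one$ is killed by $1+\rho+\rho^2$, so an invariant has the form $\sum_{j\ge1}c_j(1+\rho+\rho^2)x^j$. This has a pole at $0$ unless all $c_j$ vanish.

(b) For $j\ge0$, the functions $\hr x^j$ and $\hr^2x^j=-\theta_1^{-1}\rho^2x^j$ are nonzero multiples of $x/(x;q)_{j+2}$ and $x^{-j-1}/(x;q)_{1-j}$. So $\be$ and the triples $x^j,\hr x^j,\hr^2x^j$ ($j\ge0$) form a basis of $R$, and $\hr$ permutes it.
\end{proof}

\subsection*{The system in disguise}

Until the end of Section~\ref{solve} we keep $n\ge0$ fixed and write
\[
s=q^n,\qquad t=q^{n+1},\qquad\nu=1+st,\qquad\phi_r=\frac{x^{n+1}}{(x;q)_r}.
\]
Then
\begin{equation}\label{phi}
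\theta_1\phi_{r+1}=q^{-r}(\phi_{r+1}-\phi_r),\qquad
t\,\theta_2^{-1}\phi_{r+1}=\phi_r,\qquad
\tau\phi_r=q^{n+1-r}(\phi_{r+1}-\phi_r).
\end{equation}
Let $\varepsilon_0=\varepsilon_{n+1}=1$ and $\varepsilon_r=2$ for $1\le r\le n$. To arbitrary vectors $(u_0,\dots,u_n)$ and $(v_0,\dots,v_n)$ attach
\[
\bu=\sum_{i=0}^nu_ix^i,\qquad
\bv=\sum_{j=0}^nv_j\tau^j\be=\sum_{j=0}^nv_j\frac{q^{\binom j2}x^j}{(x;q)_{j+1}},\qquad
\Psi=\bv-\theta_2^{-1}\bu .
\]

\begin{lem}\label{trans}
The system \eqref{S0}--\eqref{S2} holds if and only if $\Psi=O(x^{n+1})$ at $x=0$ and
\begin{equation}\label{star}
(1-\tau)\Psi+v_n\tau^{n+1}\be+u_n\rho(x^{n+1})=C\bu+\rho\bigl((1+x)\bu\bigr)+u_0 .
\end{equation}
For the solution \eqref{uv},
\begin{equation}\label{Psi}
t\,\Psi=\sum_{r=0}^{n+1}\varepsilon_rZ_{n+1,r}\,\phi_r .
\end{equation}
\end{lem}

\begin{proof}
Since $\be=(1+\tau)\one$,
\[
\Psi=v_0-u_0+\sum_{j=1}^n(v_{j-1}+v_j)\tau^j\one-\sum_{i=1}^n(u_i-u_{i-1})(x/q)^i+u_n(x/q)^{n+1}+v_n\tau^{n+1}\one .
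\]
By the $q$-binomial theorem, $\tau^j\one=q^{\binom j2}x^j/(x;q)_j=\sum_{i\ge1}M_{ij}(x/q)^i$ for $j\ge1$. So $\Psi=O(x^{n+1})$ is equivalent to \eqref{S0} and \eqref{S1}.

For the solution \eqref{uv} and $i>n$, equation \eqref{ell} and Lemma~\ref{alpha} give
\[
\sum_{j=1}^nM_{ij}(v_{j-1}+v_j)=\frac{2q^i}{t}\sum_{r=1}^n\qb{i-n+r-2}{r-1}Z_{n+1,r}.
\]
Multiplying by $(x/q)^i$ and summing over $i>n$ yields the terms $1\le r\le n$ of \eqref{Psi}. The other two terms come from $u_n=v_n=Z_n$ and \eqref{ends}.

Next, $(1+q^i\tau)\theta_2^i\one=\theta_2^i(1+\tau)\one=\theta_2^{i+1}\one$, so $(-\tau;q)_i\one=\theta_2^i\one$. By \eqref{rhox},
\[
\sum_jM_{ij}\tau^j\be=q^i\tau(-q\tau;q)_{i-1}\be=q^i\tau\theta_2^i\one=\rho(x^i).
\]
Multiply \eqref{S2} by the linearly independent functions $\tau^j\be$ and sum. The result is the equivalent equation
\[
(1-\tau)\bv-v_0\be+v_n\tau^{n+1}\be=\rho\bigl((1+x)\bu-u_0-u_nx^{n+1}\bigr).
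\]
If $u_0=v_0$, this is \eqref{star}, because $\be=\one+\rho\one$ and $(1-\tau)\bv=(1-\tau)\Psi-C\bu$.
\end{proof}

\subsection*{The key identity}

Put
\[
h_k=t^k\qb{n+k}{n}\qb{2n-k}{n},\qquad
\Phi=\sum_{k=0}^nh_k\phi_{k+1},\qquad\Phi^*=\sum_{k=0}^nq^kh_k\phi_{k+1}.
\]
Coefficients of this form occur in the refined count of descending plane partitions in~\cite{MRR}. The two functions satisfy
\begin{align}
t\,\theta_2^{-1}\Phi&=\Phi-\theta_1\Phi^*,\label{i}\\
\theta_2^{-1}(\Phi^*-\nu\Phi)&=(s\theta_1-\nu)\Phi+t\Phi^*.\label{ii}
\end{align}
Equation \eqref{i} is immediate from \eqref{phi}. Again by \eqref{phi}, the left side of \eqref{ii} minus the right side equals
\[
\sum_{k=0}^nh_k\Bigl((1-q^{n-k})(1-tq^k)\phi_{k+1}-t^{-1}(1-q^k)(1-q^{2n+1-k})\phi_k\Bigr).
\]
This vanishes because $h_{k+1}(1-q^{k+1})(1-q^{2n-k})=t\,h_k(1-q^{n-k})(1-tq^k)$.

Multiply \eqref{ii} by $\theta_1$, eliminate $\theta_1\Phi^*$ by \eqref{i}, and apply $q^{-1}\theta_2$. We obtain $\cL\Phi=0$, where
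\begin{align*}
\cL&=(s-\theta_1)(1-t\theta_1)\theta_2-\nu(1-\theta_1)+t\theta_2^{-1}\\
&=s\theta_2+t\theta_2^{-1}+t\theta_1^2\theta_2+\nu(\theta_3^{-1}-1+\theta_1).
\end{align*}

\begin{lem}\label{syz}
$\Phi+\rho\Phi+\rho^2\Phi=0$.
\end{lem}

\begin{proof}
Using $t\theta_2^2\theta_3=-s\theta_1^{-1}\theta_2$ and $s\theta_3=-t\theta_1^{-1}\theta_2^{-1}$, one checks term by term that $\sigma(\cL)=-\theta_1^{-1}\cL$. So $\rho$ preserves the kernel of $\cL$ in $R$. If a nonzero element of the kernel has order $d$ at $x=0$, then $sq^d-\nu+tq^{-d}=0$, whence $d=n+1$ or $d=-n$. The kernel therefore has dimension at most two.

It follows that the minimal polynomial of the vector $\Phi$ under $\rho$ has degree at most two and divides $X^3-1$. By Lemma~\ref{inv}(a) it is not $X-1$. Since $X^2+X+1$ is irreducible over $\mathbb Q(q)$, it is the only remaining possibility.
\end{proof}

Now define
\[
\ba=\Phi^*-st\,\Phi=\sum_{k=0}^na_k\phi_{k+1},\qquad
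\bc=\Phi-t\Phi^*=\sum_{k=0}^nc_k\phi_{k+1}.
\]

\begin{lem}\label{key}
There is a $\hr$-invariant $W_0\in R$ such that $(1-\rho)\bc+(\rho-\rho^2)\ba=CW_0$.
\end{lem}

\begin{proof}
The automorphism $\sigma$ permutes cyclically the operators
\[
E_1=\theta_3+t\theta_1^{-1},\qquad E_2=\theta_1+t\theta_2^{-1},\qquad E_3=\theta_2+t\theta_3^{-1}=(1-t\theta_1)\theta_2 .
\]
Put $E=sE_1+E_2-(1+s)E_3$, so that $E+\sigma(E)+\sigma^2(E)=0$, and let
\[
\Theta=sE_1\Phi-E_3\Phi+(1+\nu)\Phi-3\Phi^*.
\]
We claim that
\begin{equation}\label{three}
E\Phi=3\ba-A\Theta,\qquad\sigma(E)\Phi=3(\bc-\ba)-B\Theta,\qquad\sigma^2(E)\Phi=-3\bc-C\Theta .
\end{equation}
The third identity follows from the first two, since $A+B+C=0$.

For the first, write $\Phi^-=t\theta_2^{-1}\Phi$. From $\theta_1\theta_3=-q\theta_2^{-1}$, the definition of $E_2$, and $\cL\Phi=0$, respectively, we get
\[
-s\theta_1E_1\Phi=\Phi^--st\Phi,\qquad E_2\Phi=\Phi^-+\theta_1\Phi,\qquad
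-(s-\theta_1)E_3\Phi=\Phi^--\nu(1-\theta_1)\Phi .
\]
Now $E\Phi+A\Theta$ is the sum of the three left sides minus $(1+\theta_1)\bigl((1+\nu)\Phi-3\Phi^*\bigr)$. Hence, by \eqref{i},
\[
E\Phi+A\Theta=3\Phi^--3\nu\Phi+3(1+\theta_1)\Phi^*=3\Phi^*-3st\Phi=3\ba .
\]

For the second, the formula for $s\theta_1E_1\Phi$ and \eqref{i} give $sE_1\Phi-\Phi^*=(st-1)\theta_1^{-1}\Phi$. Applying $\theta_2^{-1}$ and using \eqref{i} once more,
\[
\theta_2^{-1}(sE_1\Phi-\Phi^*)=s^{-1}(st-1)(\theta_1^{-1}\Phi-\Phi^*)=E_1\Phi-t\Phi^*.
\]
Since $\theta_2^{-1}E_3=1-s\theta_1$, we obtain
\begin{align*}
\theta_2^{-1}\Theta&=E_1\Phi-t\Phi^*-(1-s\theta_1)\Phi+(1+\nu)\theta_2^{-1}\Phi-2\theta_2^{-1}\Phi^*,\\
\sigma(E)\Phi+\Theta&=s\theta_1\Phi+(\nu-1)\theta_2^{-1}\Phi-E_1\Phi+(1+\nu)\Phi-3\Phi^*.
\end{align*}
Add these and use \eqref{ii}:
\[
\sigma(E)\Phi+B\Theta=(2s\theta_1+\nu)\Phi-(3+t)\Phi^*-2\theta_2^{-1}(\Phi^*-\nu\Phi)
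=3\nu\Phi-3(1+t)\Phi^*=3(\bc-\ba).
\]
This proves \eqref{three}.

Finally, apply $\sigma^2(E)$ to Lemma~\ref{syz}. By \eqref{three} and \eqref{ABC},
\[
0=\sigma^2(E)\Phi+\rho\,\sigma(E)\Phi+\rho^2E\Phi
=-3\bigl((1-\rho)\bc+(\rho-\rho^2)\ba\bigr)-C(1+\hr+\hr^2)\Theta .
\]
So $W_0=-\frac13(1+\hr+\hr^2)\Theta$ has the required property.
\end{proof}

\section{The Fall of Troy}\label{solve}

\subsection*{The solution}

We have $a_k=q^k(1-q^{2n+1-k})h_k$ and $c_k=(1-tq^k)h_k$. Put $\kappa=(1-t)\qb{3n+2}{n}$. Replacing $q$ by $1/q$ multiplies $\qb Nk$ by $q^{-k(N-k)}$, and we find
\begin{equation}\label{ac}
a_k=\kappa\,p_{n+1,k}(q),\qquad c_{n-k}=\kappa\,p_{n+1,k}(1/q).
\end{equation}
Starting from $U_{n+1}=0$ and $Y_0=0$, define $U_r$ and $Y_r$ by
\begin{alignat*}{2}
(1+q^{-r})U_r&=a_r+q^{-r-1}U_{r+1}&\qquad&(0\le r\le n),\\
(1+q^{n+1-r})Y_r&=c_{r-1}+q^{n+2-r}Y_{r-1}&&(1\le r\le n+1).
\end{alignat*}
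The first recurrence has the solution $U_r=q^r\sum_{k=r}^n a_k/\prod_{i=r}^k(1+q^i)$. The second is obtained from the first by reversing the indices and inverting~$q$. By \eqref{ac},
\begin{equation}\label{UY}
U_r=\tfrac12\kappa\,\varepsilon_rL_{n+1,r}(q),\qquad
Y_r=\tfrac12\kappa\,\varepsilon_rL_{n+1,n+1-r}(1/q)\qquad(0\le r\le n+1).
\end{equation}
Let $U=\sum_rU_r\phi_{r+1}$ and $Y=\sum_rY_r\phi_r$. By \eqref{phi}, the recurrences say that
\begin{equation}\label{AU}
AU=U_0x^{n+1}-\ba,\qquad(1-\tau)Y=\bc-Y_{n+1}\phi_{n+2}.
\end{equation}
We shall show that
\begin{equation}\label{cand}
\Psi:=\theta_2^{-1}U+Y=t^{-1}\sum_{r=0}^{n+1}(U_r+tY_r)\phi_r
\end{equation}
comes from a solution of the linear system. It is clearly $O(x^{n+1})$, so we have to find $\bu$ and $\bv$ and verify \eqref{star}.

\subsection*{Verification of \eqref{star}}

Consider
\[
\Gamma=(1-\tau)\Psi+Y_{n+1}\phi_{n+2}+U_0\,\rho(x^{n+1})=\bc-CU+U_0\,\rho(x^{n+1}).
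\]
Substitute $U_0x^{n+1}=\ba+AU$, and use Lemma~\ref{key} and \eqref{ABC}:
\begin{align*}
(1-\rho)\Gamma&=(1-\rho)\bc+(\rho-\rho^2)\ba-CU+A\hr U+B\hr U-C\hr^2U\\
&=C\bigl(W_0-(1+\hr+\hr^2)U\bigr).
\end{align*}
The function in the last bracket is $\hr$-invariant. By Lemma~\ref{inv}(b) it equals $(1+\hr+\hr^2)\bu+c\,\be$ for some polynomial $\bu=\sum u_ix^i$ and some constant $c$. Put
\[
\Gamma'=C\bu+\rho\bigl((1+x)\bu\bigr)=C\bu-B\hr\bu .
\]
By \eqref{ABC}, $(1-\rho)\Gamma'=C(1+\hr+\hr^2)\bu$. Also $C\be=-(1-\rho)\one$. Hence $\Gamma-\Gamma'+c$ is $\rho$-invariant. It has no pole at $0$, so it vanishes by Lemma~\ref{inv}(a). Since $\Gamma(0)=0$ and $\Gamma'(0)=-u_0$, we conclude that
\begin{equation}\label{GG}
\Gamma=\Gamma'+u_0 .
\end{equation}

Now put $\bv=\Psi+\theta_2^{-1}\bu$. Equation \eqref{GG} becomes
\[
(1-\tau)\bv=u_0+\rho\bigl((1+x)\bu-U_0x^{n+1}\bigr)-Y_{n+1}\phi_{n+2}.
\]
By \eqref{rhox}, the right side vanishes at $x=\infty$. The operator $1-\tau$ preserves the order at infinity, since it multiplies a leading term $x^d$ by $1+q^d$. So $\bv$ vanishes at infinity too. This has two consequences.

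First, $-\theta_2^{-1}\bu$ is the polynomial part of $\Psi$. By \eqref{cand}, this gives $\deg\bu\le n$ and $u_n=U_0$.

Second, $\bv$ is a proper fraction with denominator $(x;q)_{n+1}$, so $\bv=\sum_{j=0}^nv_j\tau^j\be$ for certain constants $v_j$. Comparing the poles of $\bv$ and $\Psi$ at $x=q^{-n}$ gives $Y_{n+1}=q^{\binom{n+1}2}v_n$, that is, $Y_{n+1}\phi_{n+2}=v_n\tau^{n+1}\be$.

Thus \eqref{GG} is exactly \eqref{star}. By Lemma~\ref{trans}, $(u,v)$ solves the system. It is therefore a multiple of \eqref{uv}, and a nonzero one because $\Psi\ne0$. Comparing \eqref{Psi} with \eqref{UY} and \eqref{cand}, and normalizing by \eqref{sumL}, we obtain
\begin{equation}\label{ratio}
\frac{Z_{n+1,r}}{Z_{n+1}}=\frac{L_{n+1,r}(q)+t\,L_{n+1,n+1-r}(1/q)}{1+t}\qquad(0\le r\le n+1).
\end{equation}

\subsection*{The product}

Let $n\ge1$. Removing the orbit of $(1,1,n+1)$ from a TSPP counted by $Z_{n+1,1}$ leaves an arbitrary element of $T(n)\setminus T(n-1)$. Hence $Z_{n-1}=Z_{n+1,0}-q^{-1}Z_{n+1,1}$. From the definitions and \eqref{ac},
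\[
L_{n+1,0}(q)-q^{-1}L_{n+1,1}(q)=\frac{\qb{2n+1}{n}}{\qb{3n+2}{n}},\qquad
L_{n+1,n}(1/q)=\frac{\qb{2n}{n}}{(1+q^n)\qb{3n+2}{n}},\qquad L_{n+1,n+1}=0 .
\]
So \eqref{ratio} gives
\[
\frac{Z_{n-1}}{Z_{n+1}}
=\frac{\qb{2n+1}{n}-\frac{q^n}{1+q^n}\qb{2n}{n}}{(1+q^{n+1})\qb{3n+2}{n}}
=\frac{(1-q^{3n+1})\,(q^n;q)_n}{(q^{2n+2};q)_{n+1}}.
\]
Let $\Pi_n$ be the product in Theorem~\ref{main}. Telescoping over $i$ gives $\Pi_n/\Pi_{n-1}=(q^{n+1};q^2)_n/(q^n;q)_n$. Since
\[
(q^{n+1};q^2)_n\,(q^{n+2};q^2)_{n+1}=\frac{(q^{n+1};q)_{2n+2}}{1-q^{3n+1}},
\]
we get $\Pi_{n-1}/\Pi_{n+1}=Z_{n-1}/Z_{n+1}$. As $Z_0=1=\Pi_0$ and $Z_1=1+q=\Pi_1$, it follows that $Z_n=\Pi_n$ for all~$n$. Together with \eqref{ratio}, this proves Theorem~\ref{main}.\qed

\section{The Shield of Achilles}\label{shield}

A TSPP is determined by the steps of its paths, which correspond to lozenges in a sixth of the hexagon. We now count TSPPs with an arbitrary set of prescribed steps. That some Pfaffian does this is to be expected from~\cite{O,Ste90}. What is new is that its entries are explicit.

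For $m\ge0$ and a vertex $Q=(a,b)$ with $a\ge1$, put
\[
\alpha_m(Q)=\sum_{j>m}g(Q,(j,0))+q^{\binom a2-a(m+1)}\sum_{r=a}^m\qb{b-m+r-1}{r-a}\frac{Z_{m+1,r}}{Z_m}.
\]
For any vertex $P$, put
\[
\beta_m(P)=\sum_{i=1}^mg((0,i),P)\Bigl(1-q^i\alpha_m(1,i-1)-2\sum_{l=i+1}^mq^l\alpha_m(1,l-1)\Bigr).
\]
By Theorem~\ref{main}, these are finite sums of explicit products.

Let $P_c\to Q_c$ ($1\le c\le k$) be distinct steps, with weights $w_c$. We treat $P_1,Q_1,\dots,P_k,Q_k$ as $2k$ different symbols, in this order, even if some vertices coincide. Put $\omega_m(P_c)=\beta_m(P_c)$ and $\omega_m(Q_c)=\alpha_m(Q_c)$. Define a skew-symmetric matrix $K_0$ by
\begin{gather*}
K_0(P_c,P_d)=0,\qquad K_0(Q_c,P_d)=g(Q_c,P_d),\\
K_0(Q_c,Q_d)=\sum_{j,j'}\sgn(j'-j)\,g(Q_c,(j,0))\,g(Q_d,(j',0)).
\end{gather*}

\begin{thm}\label{corr}
The sum of $q^{|\pi/S_3|}$ over all $\pi\in T(n)$ whose paths use the $k$ given steps is
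\[
w_1\cdots w_k\,Z_n\Pf K_n,
\]
where $K_n$ is the $2k\times2k$ matrix
\[
K_n(X,X')=K_0(X,X')+\sum_{m=0}^{n-1}\bigl(\omega_{m+1}(X)\,\omega_m(X')-\omega_m(X)\,\omega_{m+1}(X')\bigr).
\]
\end{thm}

For example, conditions $\pi_{c,n}=r_c$ for $c=1,\dots,l$, with $r_l\ge l$, prescribe the initial steps of the first $l$ paths. So the theorem includes the corresponding $l$-fold refinement of $Z_n$.

\begin{proof}
Put $G_{id}=g((0,i),P_d)$, $F_{cj}=g(Q_c,(j,0))$ and $H_{cd}=g(Q_c,P_d)$. Multiply the weight of the $c$-th step by $1+\delta_c$, and let $D=\operatorname{diag}(w_c\delta_c)$. The path matrix becomes $M+GD(1-HD)^{-1}F$, and $HD$ is nilpotent because the graph is acyclic. By the Schur complement formula, the $(I,J)$ minor of the new path matrix is
\[
\det\begin{pmatrix}M_{IJ}&-G_ID\\F_J&1-HD\end{pmatrix}.
\]
The sum we want is the coefficient of $\delta_1\cdots\delta_k$ in the sum of all these minors, namely
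\begin{equation}\label{minors}
(-1)^kw_1\cdots w_k\sum_{I,J}\det\begin{pmatrix}M_{IJ}&G_I\\F_J&H\end{pmatrix}.
\end{equation}
Here $I\subseteq\{1,\dots,n\}$, and $J$ runs over all sets of $|I|$ positive integers.

Take a vector space with basis $\xi_j$ (for $j$ up to a sufficiently large bound) and $\eta_d,\zeta_d$ ($1\le d\le k$). Identify the symbols with the vectors
\[
P_d=\zeta_d,\qquad Q_c=\sum_jF_{cj}\xi_j+\sum_dH_{cd}\eta_d,
\]
and put $R_i=\sum_jM_{ij}\xi_j+\sum_dG_{id}\eta_d$. In the exterior algebra of the dual space define
\[
\Omega_0=(1+\xi_1^*)(1+\xi_2^*)\cdots\prod_d(1+\eta_d^*\zeta_d^*),\qquad\Omega_m=(1+\iota_m)\Omega_{m-1},
\]
where $\iota_m$ inserts $R_m$ as the first argument. Thus
\[
\Omega_m(X_1,\dots,X_l)=\sum_{I\subseteq\{1,\dots,m\}}\Omega_0\bigl((R_i)_{i\in I},X_1,\dots,X_l\bigr).
\]
The sum of determinants in \eqref{minors} is $\Omega_n(Q_1,P_1,\dots,Q_k,P_k)$. So \eqref{minors} equals
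\[
w_1\cdots w_k\,\Omega_n(P_1,Q_1,\dots,P_k,Q_k).
\]

The constant term of $\Omega_m$ is $Z_m$. For $Q_c=(a,b)$, equation \eqref{ell} and Lemma~\ref{alpha} give $\Omega_m(Q_c)=\ell_m(f_{a,b})=Z_m\alpha_m(Q_c)$. Expansion along the last column gives
\[
\Omega_m(P_d)=\tfrac12\sum_{i=1}^mG_{id}(u_{i-1}+u_i),
\]
where the $u_i$ are the numbers \eqref{uv} of size $m$. By \eqref{ell} and $u_m=Z_m$,
\[
\tfrac12(u_{i-1}+u_i)=Z_m-\ell_m(M_i)-2\sum_{l=i+1}^m\ell_m(M_l),
\]
so $\Omega_m(P_d)=Z_m\beta_m(P_d)$. We may therefore use the name $\omega_m$ for the part of $\Omega_m/Z_m$ of degree one.

We claim that $\Omega_m=Z_m(1+\omega_m)\exp K_m$, for $2$-forms $K_m$ satisfying
\[
K_0=\sum_{j<j'}\xi_j^*\xi_{j'}^*+\sum_d\eta_d^*\zeta_d^*,\qquad K_{m+1}=K_m+\omega_{m+1}\omega_m .
\]
For $m=0$ this follows by repeated use of the identity $(1+\gamma)(1+\gamma')=(1+\gamma+\gamma')\exp(\gamma\gamma')$ for $1$-forms. Assume it for $m$, and put $\mu=\iota_{m+1}K_m$ and $y=1+\omega_m(R_{m+1})$. Then
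\[
\Omega_{m+1}=Z_m\,(y+\omega_m+\mu+\mu\,\omega_m)\exp K_m .
\]
The parts of degree zero and one give $Z_{m+1}=yZ_m$ and $y\,\omega_{m+1}=\omega_m+\mu$. Hence $\mu\,\omega_m=y\,\omega_{m+1}\omega_m$, and the bracket equals $y(1+\omega_{m+1})\exp(\omega_{m+1}\omega_m)$. This proves the claim.

The values of the form $K_n$ on the symbols are the matrix entries in the theorem, and the value of $\exp K_n$ on $2k$ vectors is the corresponding Pfaffian.
\end{proof}

\section{Epilogue}

For real $q>0$, Theorem~\ref{main} gives a simple way to sample the corner entry of a $q$-weighted TSPP. Choose $k$ with probability $p_{n,k}(q)$. Then choose a subset of $\{1,\dots,k\}$ with probability proportional to $q$ raised to its sum, and take its largest element ($0$ if it is empty). With probability $1/(1+q^n)$, output this number. Otherwise repeat the experiment with $1/q$ in place of $q$ and subtract the result from~$n$.

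At $q=1$, the variable $k$ is binomial with $n-1$ trials and a $\mathrm{Beta}(n,n+1)$ success probability. The largest element falls short of $k$ by $d$ or more with probability at most $2^{-d}$. Hence the corner entry of a uniformly random TSPP is asymptotically normal, with mean $n/2$ and variance $n/4+n/8=3n/8$.

We do not know a bijective explanation of this sampling rule. We have also not analysed the kernel of Theorem~\ref{corr} for large $n$, which would be the natural way to study the local statistics near the centre, where the axes of symmetry meet.

\end{document}
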